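\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathcal E}
\newcommand{\step}[1]{\medskip\noindent\underline{$\triangleright$ \emph{#1}}}

\begin{document}

\title[Stable low modes and unstable high modes]{Hamiltonian PDEs in their energy space: stable low modes and unstable high modes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bernier and Gr\'ebert proved that the low super-actions of strongly non-resonant Hamiltonian PDEs are almost preserved for very long times, provided that the energy space is essentially an algebra. We show that a smooth local flow is enough. This covers nonlinear Schr\"odinger equations on tori and Klein--Gordon equations on Zoll manifolds up to and including the energy-critical power. We then prove that the result does not extend to the high modes. For the cubic Schr\"odinger equation on $\T^2$ with a typical convolution potential, and every $s>1$, some solutions grow in $H^s$ from size $\eps$ to size $1/\eps$ in a time polynomial in $1/\eps$. For this equation, the regularity needed for stability over times $\eps^{-r}$ is exactly of order $r$.
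\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

For many non-resonant Hamiltonian PDEs on confined domains, solutions of size $\eps$ in $H^s$ keep their actions, and hence their size, for times $\eps^{-r}$, provided that $s\geq s_0(r)$ \cite{Bam03,BG06,BDGS07,BMP20}. Numerical experiments \cite{CHL08} have led to the expectation that $s_0$ need not depend on $r$ \cite{BG21,BGRi}.

Bernier and Gr\'ebert \cite{BG21} took a first step in this direction. Under a strong non-resonance condition, they proved that the \emph{low} actions are almost preserved for solutions which merely have finite energy. Their theorem has two main limitations. The energy space has to be an algebra, or almost one, which restricts the applications to dimensions one and two. Moreover the high modes are not controlled. In this paper we remove the first limitation, and we prove that the second one cannot be removed.

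\subsection{Main result}
Let $\mathbf N$ be a countable set, let $\omega\in\R^{\mathbf N}$ be a family of frequencies and let $\varrho_n\geq1$ be weights. The phase space is the real Hilbert space $\E$ of the sequences $u\in\mathbb C^{\mathbf N}$ with $\|u\|^2:=\sum\varrho_n^2|u_n|^2<\infty$. Its symplectic form is $(iv,w)$, where $(v,w)=\Re\sum v_n\overline{w_n}$. The linear flow and the super-actions are
$$
(L_tu)_n=e^{-it\omega_n}u_n,\qquad J_n(u)=\sum_{\omega_k=\omega_n}|u_k|^2 .
$$
The \emph{divisor} of a family $(n_j,\sigma_j)_{1\le j\le q}$ in $\mathbf N\times\{\pm1\}$ is $\Omega=\sum_j\sigma_j\omega_{n_j}$. Its \emph{charge at $n$} is the sum of the $\sigma_j$ such that $\omega_{n_j}=\omega_n$. We set
$$
\gamma_r(n)=\inf\{\min(1,|\Omega|)\ :\ q\le r\ \text{and the charge at $n$ is not zero}\}.
$$
If $\mathbf N\subset\Z^d$, we call $\omega$ \emph{strongly non-resonant} when, for every $r$, $\gamma_r(n)\geq c_r\langle n\rangle^{-\alpha_r}$ with $c_r>0$. For distinct frequencies, this is Definition 1.1 of \cite{BG21}.

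\begin{definition}\label{def:flow}
A \emph{smooth symplectic flow of order $p\geq3$} is a family $(\Phi_t)_{|t|\le1}$ of smooth symplectic maps, from a ball $B\subset\E$ centered at $0$ into $\E$, such that
\begin{itemize}
\item $t\mapsto\Phi_t(u)$ is continuous, and each $\mathrm d^k\Phi_t$ is bounded near $0$ uniformly in $t$;
\item for small $u$ and $|t|,|t'|,|t+t'|\le1$,
$$\Phi_{t+t'}(u)=\Phi_t(\Phi_{t'}(u))\quad\text{and}\quad\|\Phi_t(u)-L_tu\|\lesssim\|u\|^{p-1}.$$
\end{itemize}
It is \emph{analytic} if the $\Phi_t$ extend to uniformly bounded holomorphic maps on a ball of the complexification of $\E$. A \emph{trajectory} is a curve $u:I\to B$, on an interval containing $0$, such that $u(t+t')=\Phi_{t'}(u(t))$ whenever $t,t+t'\in I$ and $|t'|\le1$.
\end{definition}

\begin{theorem}\label{thm:main}
Consider a smooth symplectic flow of order $p$. For every $r\geq p$ there is $A_r\geq1$ with the following property. If $\gamma_r(n)>0$ and if a trajectory satisfies $\|u(t)\|\le\eps$ on $I$, then for $t\in I$
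\begin{equation}\label{eq:main}
|J_n(u(t))-J_n(u(0))|\le\eps^2\big(\delta^{p-2}+|t|\,\delta^{r-1}\big),\qquad \delta:=A_r\,\gamma_r(n)^{-\frac1{p-2}}\,\eps .
\end{equation}
If the flow is analytic, one can take $A_r=A^r$ with $A$ independent of $r$.
\end{theorem}

Replacing $r$ by $r+p-1$, we get in particular
\begin{equation}\label{eq:poly}
|t|\le\eps^{-r}\quad\Longrightarrow\quad|J_n(u(t))-J_n(u(0))|\le C_r\,\gamma_{r+p}(n)^{-r-1}\,\eps^p .
\end{equation}
For strongly non-resonant frequencies, this is the estimate $C_r\langle n\rangle^{\beta_r}\eps^p$ of \cite{BG21}.

\subsection{Comments}\hfill

\noindent$\bullet$ \emph{No assumption on the vector field.} The nonlinearity need not map $\E$ into itself, and nothing is asked of its coefficients. Conservation of the energy only serves to keep $\|u(t)\|$ small. When the nonlinearity is smooth on $\E$ with locally bounded derivatives, Picard iteration provides the flow. So the one-dimensional theorems of \cite{BG21} on the low actions are special cases. The forcing term allowed in \cite[Theorem 5.1]{BG21} is used there for Taylor and truncation remainders, and we do not need it.

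\noindent$\bullet$ \emph{Earlier extensions.} Bernier, Gr\'ebert and Rivi\`ere \cite{BGRi} treated Klein--Gordon equations on $\mathbb S^2$, with a loss $\eps^{-\nu}$. They regarded the algebra property as apparently unavoidable, and left open the cases of $\mathbb S^3$ and of Zoll manifolds. Bernier, Gr\'ebert and Robert \cite{BGRo} first brought Strichartz estimates into these normal forms, for the quintic Schr\"odinger equation in $H^s(\T)$, $s>2/5$. They left open the cubic equation in $L^2(\T)$. Their theorem also deals with slowly growing norms and is not contained in ours.

\subsection{Applications}
We first consider
\begin{equation}\label{NLS}\tag{NLS}
i\partial_tu=-\Delta u+V\star u+g(|u|^2)u,\qquad x\in\T^d .
\end{equation}
Here $u=\sum u_ne^{in\cdot x}$ and $(V\star u)_n=V_nu_n$, with $V_n$ real and bounded, so that $\omega_n=|n|^2+V_n$. The real polynomial $g$ vanishes at the origin to order $(p-2)/2\geq1$, and its degree $k$ satisfies $k(d-2)\le2$. This includes the energy-critical equations on $\T^3$ and $\T^4$. We take $\E=H^1(\T^d)$. If $d=k=1$ we may also take $\E=L^2(\T)$.

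By a \emph{random potential} we mean that the $V_n$ are independent and uniform in $[-w_n,w_n]$, where $\sigma>0$ and
$$
\text{(P)}\quad w_n=\langle n\rangle^{-\sigma}\qquad\text{or}\qquad\text{(A)}\quad w_n=e^{-\sigma|n|}.
$$
Almost surely the frequencies are then distinct, so that $J_n=|u_n|^2$. In case (P) they are also strongly non-resonant (Proposition \ref{prop:gamma}).

\begin{theorem}\label{thm:NLS}
Let $u$ be the global solution of \eqref{NLS} with a datum of small norm $\eps$ in $\E$, and set $\ell=\log(1/\eps)$.

\emph{(i)} If $\omega$ is strongly non-resonant, then for all $r$ and $n$
$$|t|\le\eps^{-r}\quad\Longrightarrow\quad|J_n(u(t))-J_n(u(0))|\le C_r\langle n\rangle^{\beta_r}\eps^p.$$

\emph{(ii)} For almost every random potential and every $\nu>0$, there is $c>0$ such that, for $\eps$ small enough, $\big||u_n(t)|^2-|u_n(0)|^2\big|\le\eps^{p-\nu}$ whenever
\begin{align*}
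&|n|\le e^{\sqrt\ell}\quad\text{and}\quad|t|\le\exp(c\,\ell\log\ell)&&\text{in case \emph{(P)}},\\
&|n|\le c\,\ell\quad\text{and}\quad|t|\le\exp(c\,\ell^2/\log\ell)&&\text{in case \emph{(A)}}.
\end{align*}
\end{theorem}

For $d=2$, (i) removes the loss in the exponent of $\eps$ found in \cite{BG21}. The first time scale in (ii) is the one obtained in \cite{BGRo} for $d=1$. The second one has been reached for very smooth data \cite{BCGW}, and for special non-decaying potentials \cite{BG22}.

Next, let $\mathcal M$ be a compact Zoll manifold of dimension $d\geq2$, and consider
\begin{equation}\label{KG}\tag{KG}
\partial_t^2\psi=\Delta\psi-m\psi+\sum_{j=p-1}^kg_j(x)\psi^j,\qquad g_j\in L^\infty(\mathcal M;\R),
\end{equation}
with $m>0$, $p\geq3$ and $k(d-2)\le d+2$. We expand $u=(m-\Delta)^{1/4}\psi+i(m-\Delta)^{-1/4}\partial_t\psi$ in a real eigenbasis of $\Delta$. Then $J_n$ is the harmonic energy of a single eigenspace.

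\begin{theorem}\label{thm:KG}
For all but countably many $m>0$, the solutions of \eqref{KG} with data of small norm $\eps$ in $H^1\times L^2$ are global and satisfy, for all $r$ and $n$,
$$|t|\le\eps^{-r}\quad\Longrightarrow\quad|J_n(u(t))-J_n(u(0))|\le C_{r,n}\,\eps^p.$$
If $\mathcal M=\mathbb S^d$, then for almost all $m>0$ one can take $C_{r,n}=C_r\langle\omega_n\rangle^{\beta_r}$.
\end{theorem}

\subsection{The high modes}
One would like to control all the modes, or at least the $H^s$ norm for one $s$ independent of $r$. Both statements are false for
\begin{equation}\label{NLS2}\tag{$\mathrm{NLS}^2$}
i\partial_tu=-\Delta u+V\star u+|u|^2u,\qquad x\in\T^2,
\end{equation}
which is one of the examples of \cite{BG21}.

\begin{theorem}\label{thm:inst}
Let $s\geq1$ and $0<\sigma\le s$. Assume that $|V_n|\lesssim\langle n\rangle^{-\sigma}$ and that the frequencies are distinct and strongly non-resonant. There are $c,C>0$ such that the following holds for all $\eps\in(0,1]$.

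\emph{(i)} If $s>1$, for every $K\geq2$ there are a smooth solution of \eqref{NLS2} and a time $T$ with
$$
\|u(0)\|_{H^s}\le\eps,\qquad\|u(T)\|_{H^s}\geq K\eps,\qquad0<T\le K^C\eps^{-2-8s/\sigma}.
$$

\emph{(ii)} If $s=1$, there are a smooth solution, a time $0<T\le C\eps^{-2-8/\sigma}$ and a mode $|n|\le C\eps^{-4/\sigma}$ with
$$\|u(0)\|_{H^1}\le\eps,\qquad\langle n\rangle^2\big(|u_n(T)|^2-|u_n(0)|^2\big)\geq c\,\eps^2.$$
\end{theorem}

The condition $\sigma\le s$ can always be met by decreasing $\sigma$. With $K=\eps^{-2}$, the norm goes from $\eps$ to $1/\eps$ in polynomial time. The linear dependence of the exponent on $s$ is sharp. To state this, let $T_s(\eps)$ be the largest time up to which all smooth solutions with $\|u(0)\|_{H^s}\le\eps$ satisfy $\|u(t)\|_{H^s}\le2\eps$.

\begin{theorem}\label{thm:sharp}
In case \emph{(P)} there is $c=c(\sigma)>0$ such that, almost surely, for all $s\geq1/c$ and all $\eps$ small enough,
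$$\eps^{-cs}\le T_s(\eps)\le C_{s,V}\,\eps^{-2-8s/\sigma}.$$
\end{theorem}

The lower bound adapts the one-dimensional result of Biasco, Massetti and Procesi \cite{BMP20}. The main point is the upper bound.

Growth from small $H^s$ data was discovered for $V=0$ in \cite{CKSTT}, quantified in \cite{GK15}, and extended to convolution potentials by Guardia \cite{Gua14}. For data that are small in $H^s$, the time bounds of \cite{GK15,Gua14} are super-polynomial, so they are compatible with stability for all times $\eps^{-r}$. For $V=0$, unbounded orbits have recently been obtained by Chen \cite{Che26}.

In the other direction, \cite{BG22} proves $H^s$ stability for every $s>d/2$ with special non-decaying potentials, and conjectures that some slow polynomial decay can be allowed. For $d\geq2$, Theorem \ref{thm:inst} excludes this for every potential with distinct, strongly non-resonant frequencies. It says nothing about potentials that are constant on dyadic blocks, like those of \cite{BG22}. We also leave open the existence of such an instability in dimension one, and the optimality of the times in Theorem \ref{thm:NLS}(ii).

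\subsection{Scheme of the proof}
For Theorem \ref{thm:main} we normalize the flow instead of the Hamiltonian. At each order, the terms to be removed form a cocycle over the linear flow. A time average of this cocycle solves the homological equation, and it is bounded on $\E$ because the flow is.

Theorem \ref{thm:inst} turns the stability of the low modes against the high ones. We put a little mass on finitely many low modes. Their actions stay frozen for arbitrarily long polynomial times. To second order, a pair $a,b$ of such modes shifts the frequencies of the high modes on the line orthogonal to $a-b$, by an amount which does not decay along this line. Since $V_n$ does decay, we can prescribe the frequencies of a finite set of high modes exactly. We choose them so that these modes interact through resonant triads around one pump mode. The resulting system is a dyadic shell model, in which the cascade is elementary.

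\subsection{Outline of the work and notations}
Section \ref{sec:NR} contains the small divisor estimates. Theorem \ref{thm:main} is proved in Section \ref{sec:NF} and applied in Section \ref{sec:app}. Section \ref{sec:high}, on the high modes, is independent of Sections \ref{sec:NF} and \ref{sec:app}. We write $u^1=u$, $u^{-1}=\bar u$ and $\|u\|_{H^s}^2=\|u\|_{h^s}^2=\sum\langle n\rangle^{2s}|u_n|^2$, and we identify $\Z^2$ with $\Z[i]$.

\section{Non-resonance conditions}\label{sec:NR}

\subsection{Random potentials}
The next lemma is a form of the scale separation used in \cite{BG21,BGRo}. Set $\mathcal N(\eta)=2\,\#\{m:w_m>\eta\}$.

\begin{lemma}\label{lem:cover}
Fix $n$, an integer $l\ne0$, a function $x$ of $(V_m)_{m\ne n}$, and $\eta_1\geq\dots\geq\eta_q>0$. The probability that
$$\operatorname{dist}(lV_n+x+f_1+\dots+f_{q-1},\Z)<\eta_q\quad\text{for some } f_i\in\{0\}\cup\{\pm V_m:m\ne n\}$$
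is at most $2q\,w_n^{-1}\sum_{j\le q}\eta_j\prod_{i<j}\mathcal N(\eta_i)$.
\end{lemma}
\begin{proof}
Order the $f_i$ by decreasing modulus, set $f_q=0$, and let $j$ be the first index with $|f_j|\le\eta_j$. Then $lV_n+x+f_1+\dots+f_{j-1}$ is within $q\eta_j$ of $\Z$. Given $(V_m)_{m\ne n}$, there are at most $\prod_{i<j}\mathcal N(\eta_i)$ choices for $(f_1,\dots,f_{j-1})$. For each of them the event has probability at most $2q\eta_j/w_n$.
\end{proof}

There is $D$ such that $\mathcal N(\eta)\le\eta^{-D}$ for $\eta\le1/2$. Hence, if $X\geq2$ and $B\geq2D+1$,
\begin{equation}\label{eq:scales}
\eta_j=X^{-B^j}\quad\Longrightarrow\quad\eta_j\prod_{i<j}\mathcal N(\eta_i)\le\eta_j^{1/2}\le X^{-B/2}.
\end{equation}

\begin{proposition}\label{prop:gamma}
Almost surely there is $C$ such that, for all $r\geq3$ and all $n$,
$$\log\frac1{\gamma_r(n)}\le C^r\log(2\langle n\rangle)\ \text{ in case \emph{(P)}},\qquad\log\frac1{\gamma_r(n)}\le C(|n|+r\log r)\ \text{ in case \emph{(A)}}.$$
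\end{proposition}
\begin{proof}
We apply Lemma \ref{lem:cover} with $q=r$, $x=0$ and $1\le|l|\le r$. Letting $X\to\infty$ in \eqref{eq:scales} shows that almost surely every $\gamma_r(n)$ is positive.

In case (P), take $X=r\langle n\rangle$. Then $\mathbb P(\gamma_r(n)<\eta_r)\le4r^3\langle n\rangle^\sigma(r\langle n\rangle)^{-B/2}$.

In case (A), $\mathcal N(e^{-y})\le y^{D'}$ for large $y$. Take all the $\eta_j$ equal to $e^{-y}$, with $y=B(|n|+r\log r)$. For $B$ large we have $y^{D'r}\le e^{y/2}$, so $\mathbb P(\gamma_r(n)<e^{-y})\le4r^3e^{\sigma|n|-y/2}$.

In both cases the probabilities are summable over $(r,n)$ for $B$ large, and we conclude by the Borel--Cantelli lemma.
\end{proof}

For Theorem \ref{thm:sharp} we need a second estimate. We call \emph{balanced} a monomial $u_{n_1}\bar u_{n_2}\cdots u_{n_{j-1}}\bar u_{n_j}$ with $j\geq4$ and $n_1-n_2+\dots-n_j=0$. Its divisor and its charges are those of the family of its factors. It is \emph{integrable} if it is a product of actions $|u_n|^2$. Its \emph{weight} is $W=\prod_i\langle n_i\rangle/\max_i\langle n_i\rangle^2$. The two largest indices are comparable, so $W$ is comparable to the product $W'$ of the other $\langle n_i\rangle$.

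\begin{proposition}\label{prop:W}
In case \emph{(P)} with $d=2$, there is $a_0=a_0(\sigma)$ such that, almost surely, the non-integrable balanced monomials of each degree $j$ satisfy $|\Omega|\gtrsim_jW^{-a_0}$.
\end{proposition}
\begin{proof}
The charges $l_n$ satisfy $\sum l_n=0$ and $\sum l_nn=0$, so at least three of them are non-zero. Thus $l_n\neq0$ for some $n$ different from the two largest indices. Fix this $n$ and the $j-2$ remaining factors. Apply Lemma \ref{lem:cover} with $q=3$, the two largest indices providing $f_1$ and $f_2$, and use \eqref{eq:scales} with $X=\lambda W'$. The probability that $|\Omega|<(\lambda W')^{-B^3}$ for some choice of the two largest indices is at most $18\,W'^\sigma(\lambda W')^{-B/2}$. If $B>2\sigma+4$, the sum of these bounds over the fixed data is finite, and it tends to $0$ as $\lambda\to\infty$.
\end{proof}

\subsection{Klein--Gordon frequencies}
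Let $\lambda_n$ be the eigenvalues of $-\Delta$ and $\omega_n=\sqrt{\lambda_n+m}$. We normalize the period of the geodesics to $2\pi$. There is then $\alpha$ such that $\operatorname{dist}(\sqrt{\lambda_n},\Z+\alpha)\to0$ \cite{Wei77,CdV79}.

\begin{proposition}\label{prop:KG}
For all but countably many $m>0$, all the $\gamma_r(n)$ are positive. On $\mathbb S^d$, for almost all $m>0$, $\gamma_r(n)\gtrsim_r\langle\omega_n\rangle^{-\alpha_r}$.
\end{proposition}
\begin{proof}
A non-trivial integer combination of distinct functions $m\mapsto\sqrt{\lambda_n+m}$ is analytic and non-constant, because their branch points differ. So, outside a countable set of masses, none of these combinations belongs to $\Z+\alpha\Z$.

Suppose that $\gamma_r(n)=0$, and take a sequence of families with non-zero charge at $n$ whose divisors tend to $0$. After extraction, the length and the signs are constant, and each index is either constant or tends to infinity. The constant indices form a non-trivial combination, which lies in the closed set $\Z+h\alpha$ for some integer $h$. This is a contradiction.

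On $\mathbb S^d$, the numbers $2\omega_n$ are of the form $\sqrt{j^2+\mu}$, with $j\geq d-1$ an integer and $\mu=4m-(d-1)^2$. They are within $O(1/j)$ of $\Z$. By \cite[Proposition 2.1]{BG21}, it is then enough to bound
$$x=k+\sum_il_i\sqrt{j_i^2+\mu},\qquad k\in\Z,\quad0<|l|_1\le r,\quad j_i\text{ distinct},$$
from below by a negative power of $J=\max j_i$. We may assume that $\mu$ is bounded and $|k|\lesssim J$.

The product of the numbers $k+\sum\pm l_i\sqrt{j_i^2+\mu}$ over all signs is a non-zero polynomial of $\Z[\mu]$, of degree at most $2^r$. For a given $J$ there are $O(J^{r+1})$ such polynomials. By the Borel--Cantelli lemma, almost every $\mu$ is at distance $\gtrsim J^{-r-3}$ from all their roots. The product is then $\gtrsim J^{-(r+3)2^r}$ in modulus, while each factor is $O(J)$. This bounds $|x|$ from below.
\end{proof}

\section{A Birkhoff normal form theorem for flows}\label{sec:NF}

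We fix $r\geq p$ and $n$ such that $\gamma:=\gamma_r(n)>0$. Let $R_\theta$ multiply $u_k$ by $e^{i\theta}$ if $\omega_k=\omega_n$, and fix the other coordinates. A map is \emph{equivariant} if it commutes with all the $R_\theta$.

\begin{theorem}\label{thm:NF}
There are a radius $\rho_*\geq\gamma^{1/(p-2)}/A_r$, with $A_r$ as in Theorem \ref{thm:main}, and an analytic symplectic map $\tau$, such that the Taylor coefficients of degree less than $r$ of $\tau\circ\Phi_t\circ\tau^{-1}$ are equivariant. Moreover, for $\|u\|\le\rho_*$ and $|t|\le1$,
\begin{align}
\|\tau(u)-u\|&\le(\|u\|/\rho_*)^{p-2}\|u\|,\label{eq:close}\\
|J_n(\tau(\Phi_t(u)))-J_n(\tau(u))|&\le(\|u\|/\rho_*)^{r-1}\|u\|^2.\label{eq:quasi}
\end{align}
\end{theorem}

Let $B_\rho$ be the ball of radius $\rho$ in the complexification of $\E$, on which $L_t$ and $R_\theta$ act unitarily. We say that $(\Psi_t)_{|t|\le1}$ is \emph{$(M,\rho)$-admissible} if the following holds.
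\begin{itemize}
\item The $\Psi_t$ are holomorphic on $B_\rho$, preserve real vectors, and satisfy $\|\Psi_t(u)-L_tu\|\le M\|u\|^{p-1}$.
\item Their homogeneous Taylor coefficients $\Psi_t^{(k)}(u)$ are continuous in $t$.
\item The group law holds up to $O(\|u\|^r)$, and $\mathrm d\Psi_t(u)$ is symplectic up to $O(\|u\|^{r-1})$.
\end{itemize}

\begin{lemma}\label{lem:step}
There are $c_0,C_0>0$, depending only on $p$, with the following property. Let $p-1\le k<r$. Let $(\Psi_t)$ be $(M,\rho)$-admissible with $M\rho^{p-2}\le c_0\gamma$, and assume that its coefficients of degree less than $k$ are equivariant. Then there is a symplectic map $\tau_k$ such that
\begin{itemize}
\item $\tau_k^{\pm1}$ are holomorphic and $2$-Lipschitz on $B_{\rho/4}$, and $\|\tau_k^{\pm1}(u)-u\|\le C_0M\gamma^{-1}\|u\|^{p-1}$;
\item $(\tau_k\Psi_t\tau_k^{-1})$ is $(C_0M,\rho/C_0)$-admissible, and its coefficients of degree at most $k$ are equivariant.
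\end{itemize}
\end{lemma}
\begin{proof}
For a continuous homogeneous polynomial $X$ of degree $k$, from $\E$ to $\E$, set
$$\mathcal A_tX=L_{-t}\circ X\circ L_t,\qquad X^\perp=X-\frac1{2\pi}\int_0^{2\pi}R_{-\theta}\circ X\circ R_\theta\,\mathrm d\theta .$$
These two operations commute. We have to remove $c_t:=(L_{-t}\Psi_t^{(k)})^\perp$.

\step{The cocycle.} In degree $k$, the group law reads
$$\Psi^{(k)}_{t+t'}=\Psi_t^{(k)}\circ L_{t'}+L_t\Psi^{(k)}_{t'}+\dots,$$
where the dots involve only coefficients of lower degree and are therefore equivariant. Hence
\begin{equation}\label{eq:cocycle}
c_{t+t'}=\mathcal A_{t'}c_t+c_{t'} .
\end{equation}
In the same way, the terms of degree $k-1$ in $(i\,\mathrm d\Psi_tv,\mathrm d\Psi_tw)=(iv,w)$ give
$$(i\,\mathrm dc_t(u)v,w)+(iv,\mathrm dc_t(u)w)=0.$$
Thus the flow of the vector field $c_t$ is symplectic.

By Cauchy's formula, $\|c_t(u)\|\le2M\|u\|^{p-1}$ on $B_\rho$ for $|t|\le1$. By \eqref{eq:cocycle}, the affine maps $X\mapsto\mathcal A_tX+c_t$ form a local one-parameter group, which extends to $t\in\R$. So \eqref{eq:cocycle} holds for all $t,t'$, and $\|c_t(u)\|\le2M(1+|t|)\|u\|^{p-1}$ on $B_\rho$.

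\step{The homological equation.} Fix a real Schwartz function $\phi$ with integral $1$ whose Fourier transform is supported in $(-1,1)$. Set $\phi_\gamma(t)=\gamma\phi(\gamma t)$. We claim that
\begin{equation}\label{eq:kill}
X=X^\perp\quad\Longrightarrow\quad\int\phi_\gamma(t)\,\mathcal A_tX(u)\,\mathrm dt=0 .
\end{equation}
By density we may assume that $u$ has finite support. Each coordinate $X(u)_j$ is then a finite sum of monomials $u_{n_1}^{\sigma_1}\cdots u_{n_k}^{\sigma_k}$. Since $X=X^\perp$, each family $(n_1,\sigma_1),\dots,(n_k,\sigma_k),(j,-1)$ which appears has a non-zero charge at $n$. As $k+1\le r$, its divisor satisfies $|\Omega|\geq\gamma$. The operator $\mathcal A_t$ multiplies the monomial by $e^{-it\Omega}$, and \eqref{eq:kill} follows.

Define $\chi(u)=\int\phi_\gamma(t)c_t(u)\,\mathrm dt$. It is a homogeneous polynomial whose flow is symplectic, and $\|\chi(u)\|\lesssim M\gamma^{-1}\|u\|^{p-1}$ on $B_\rho$. By \eqref{eq:cocycle}, $\mathcal A_{t'}c_t+c_{t'}=\mathcal A_tc_{t'}+c_t$. Integrating against $\phi_\gamma(t')$ and using \eqref{eq:kill}, we get
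\begin{equation}\label{eq:homol}
\mathcal A_t\chi=\chi-c_t .
\end{equation}

\step{The new flow.} Let $\tau_k$ be the time-one map of $\chi$. By Cauchy's estimate $\|\mathrm d\chi\|\lesssim c_0$ on $B_{\rho/2}$, so $\tau_k^{\pm1}$ have the announced properties if $c_0$ is small. By \eqref{eq:homol}, $L_{-t}\tau_kL_t$ is the time-one map of $\chi-c_t$. Gr\"onwall's lemma therefore gives, for $|t|\le1$ and $u\in B_{\rho/8}$,
$$\|\tau_k(L_tu)-L_t\tau_k(u)\|\lesssim M\|u\|^{p-1},$$
with no loss in $\gamma$. Moreover $\|\tau_k(\Psi_tu)-\tau_k(L_tu)\|\le2M\|u\|^{p-1}$. So the conjugated family is $(C_0M,\rho/C_0)$-admissible.

Its coefficients of degree less than $k$ are unchanged. Its coefficient of degree $k$ is
$$\Psi_t^{(k)}+\chi\circ L_t-L_t\chi=L_t\big(L_{-t}\Psi_t^{(k)}-c_t\big),$$
which is equivariant.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm:NF}]
In the analytic case let $\Psi_t=\Phi_t$. Otherwise let $\Psi_t$ be the Taylor polynomial of degree $r-1$ of $\Phi_t$. Its coefficients are continuous in $t$, being uniform limits of finite differences. For $M_0$ large, this family is $(M_0,\rho_0)$-admissible with $\rho_0=(c_0\gamma/M_0)^{1/(p-2)}$. In the analytic case $M_0$ does not depend on $r$.

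The quantity $M\rho^{p-2}$ does not increase in Lemma \ref{lem:step}, so we can apply it for $k=p-1,\dots,r-1$. Set $\tau=\tau_{r-1}\circ\dots\circ\tau_{p-1}$. With $C$ depending only on $p$, this map is $2^r$-Lipschitz on $B_{\rho_1}$, where $\rho_1=C^{-r}\rho_0$, and $\|\tau(u)-u\|\le C^rM_0\gamma^{-1}\|u\|^{p-1}$. The family $\tilde\Psi_t=\tau\Psi_t\tau^{-1}$ is equivariant up to $O(\|u\|^r)$, and $\|\tilde\Psi_t(u)\|\le2\|u\|$ on $B_{\rho_1}$.

Let $Y$ be the generator of $R_\theta$, so that $\mathrm dJ_n(u)w=-2(iYu,w)$. We have $Y\tilde\Psi_t(u)=\mathrm d\tilde\Psi_t(u)Yu+O(\|u\|^r)$. Hence
\begin{align*}
\mathrm d(J_n\circ\tilde\Psi_t)(u)w&=-2\big(i\,\mathrm d\tilde\Psi_t(u)Yu,\mathrm d\tilde\Psi_t(u)w\big)+O(\|u\|^r\|w\|)\\
&=\mathrm dJ_n(u)w+O(\|u\|^r\|w\|).
\end{align*}
So the holomorphic function $J_n\circ\tilde\Psi_t-J_n$ vanishes to order $r+1$ at the origin. It is bounded by $5\rho_1^2$ on $B_{\rho_1}$. By the Schwarz lemma it is bounded by $5(\|u\|/\rho_1)^{r-1}\|u\|^2$.

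This gives \eqref{eq:close} and \eqref{eq:quasi}, for $\Psi_t$ in place of $\Phi_t$, with $\rho_*=C^{-r}\rho_1$ and $C$ large. In the smooth case, replacing $\Psi_t$ by $\Phi_t$ adds an error $O_r(\|u\|^{r+1})$, which is absorbed by increasing $A_r$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm:main}]
If $\delta\geq1$ there is nothing to prove, since $0\le J_n\le\eps^2$. Otherwise $\eps\le\rho_*$. By \eqref{eq:close}, $|J_n\circ\tau-J_n|\le3\eps^2\delta^{p-2}$ along the trajectory. By \eqref{eq:quasi}, $J_n\circ\tau$ varies by at most $(1+|t|)\eps^2\delta^{r-1}$ between the times $0$ and $t$. Multiplying $A_r$ by $7$ gives \eqref{eq:main}.
\end{proof}

\section{Proofs of the applications}\label{sec:app}

\subsection{Schr\"odinger equations}
Set $\mathcal If(t)=\int_0^te^{i(t-t')\Delta}f(t')\,\mathrm dt'$. There is a Banach space $X\hookrightarrow C([0,1];\E)$ such that, for $1\le j\le k$,
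\begin{equation}\label{eq:X}
\begin{gathered}
\|e^{it\Delta}u_0\|_X\lesssim\|u_0\|,\qquad\|\mathcal If\|_X\lesssim\|f\|_{L^1\E},\\
\|\mathcal I(u_1\bar u_2\cdots u_{2j+1})\|_X\lesssim\prod_i\|u_i\|_X .
\end{gathered}
\end{equation}
For $d=1$, take $X=C_tH^1$, or $X=C_tL^2\cap L^4_{t,x}$ when $\E=L^2$ \cite{Bou93}. For $d\geq2$, take $X=C_tH^1\cap X^1$, where $X^s\hookrightarrow Y^s$ are the spaces of Herr, Tataru and Tzvetkov \cite{HTT}. The critical cases of \eqref{eq:X} are in \cite{HTT,KV}. We recall the argument, since it covers all our cases.

By duality \cite{HTT}, one has to estimate $\iint\bar v\,u_1\bar u_2\cdots u_{2j+1}$ for $v\in Y^{-1}$. For a frequency cube $C$ of side $N$ and $q>2(d+2)/d$, one has \cite{KV}
$$\|P_Cu\|_{L^q_{t,x}}\lesssim N^{\frac d2-\frac{d+2}q}\|P_Cu\|_{Y^0}.$$
Take dyadic pieces with frequencies $N_1\geq\dots\geq N_{2j+1}$ for the $u_i$ and $N_0\lesssim N_1$ for $v$. Split $v$ and $u_1$ into cubes of side $N_2$. Put $v,u_1,u_2$ in $L^q$ with $q$ slightly above $2(d+2)/d$, put $u_3$ in $L^{\tilde q}$, and put the other factors in $L^\infty$. Here $\tilde q=q$ if $d=2$, and $3/q+1/\tilde q=1$ otherwise. Since $j(d-2)\le2$, we obtain the product of the $Y^{\mp1}$ norms times $(N_0/N_1)(N_{2j+1}/N_2)^{1/2}$. This is summable by Schur's test.

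\begin{proof}[\bf Proof of Theorem \ref{thm:NLS}]
We treat $V\star u$ as a source term in $L^1\E$ on a short time interval. By \eqref{eq:X}, Duhamel's formula is then a polynomial contraction on a small ball of the complexification of $X$. Composing finitely many such steps, in both time directions, gives an analytic flow with $\Phi_t(u)=L_tu+O(\|u\|^{p-1})$.

This flow is symplectic. Indeed $H^1\subset L^{2k+2}$, so two solutions $v,w$ of the linearized equation belong to $C^0H^1\cap C^1H^{-1}$. Then $\frac{\mathrm d}{\mathrm dt}(iv,w)=0$ by the symmetry of the Hessian of the energy. For $\E=L^2$ the same follows by persistence of regularity and density.

Conservation of mass and energy gives $\|u(t)\|\lesssim\eps$ for all $t$. So (i) follows from \eqref{eq:poly}. For (ii), take $r=\lfloor c'\log\ell\rfloor$ in case (P) and $r=\lfloor c'\ell/\log\ell\rfloor$ in case (A). If $c$ and $c'$ are small, Proposition \ref{prop:gamma} and $A_r=A^r$ give $2\delta^{p-2}\le\eps^{p-2-\nu}$ and $\delta\le\eps^{1/2}$ for the modes under consideration. We apply \eqref{eq:main} for $|t|\le\eps^{-(r-p+1)/2}$.
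\end{proof}

\subsection{Klein--Gordon equations}
\begin{proof}[\bf Proof of Theorem \ref{thm:KG}]
Here $\E=H^{1/2}$. For $3\le d\le6$ and $q=\frac{d+2}{d-2}$, the solutions of $\partial_t^2\psi-\Delta\psi+m\psi=f$ on $[-1,1]\times\mathcal M$ satisfy the Strichartz estimate
$$\|(\psi,\partial_t\psi)\|_{L^\infty(H^1\times L^2)}+\|\psi\|_{L^qL^{2q}}\lesssim\|(\psi,\partial_t\psi)(0)\|_{H^1\times L^2}+\|f\|_{L^1L^2}$$
(see \cite{Kap}, and \cite{KT,Tat} for $q=2$). For $d=2$ it holds for every finite $q$, by the Sobolev embedding. Since $\|g_j\psi_1\cdots\psi_j\|_{L^1L^2}\lesssim\prod\|\psi_i\|_{L^qL^{2q}}$ for $j\le q$, the contraction principle gives an analytic flow of order $p$.

Two solutions $\varphi,\varphi'$ of the linearized equation have source terms $U\varphi$ and $U\varphi'$ in $L^1L^2$, with the same real $U$. So $\int(\varphi\,\partial_t\varphi'-\varphi'\partial_t\varphi)$ is constant and the flow is symplectic. The energy is conserved, and it is coercive near $0$ because $H^1\subset L^{k+1}$. We conclude by \eqref{eq:poly} and Proposition \ref{prop:KG}.
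\end{proof}

\section{The high modes}\label{sec:high}

Equation \eqref{NLS2} reads $i\dot u_n=\partial_{\bar u_n}H$, where $H=Z_2+P$ and
$$Z_2=\sum\omega_n|u_n|^2,\qquad P=\frac12\sum_{n_1-n_2+n_3-n_4=0}u_{n_1}\bar u_{n_2}u_{n_3}\bar u_{n_4}.$$
Smooth data give global smooth solutions. We set $\{F,F'\}=-i\sum(\partial_{u_n}F\,\partial_{\bar u_n}F'-\partial_{\bar u_n}F\,\partial_{u_n}F')$.

\subsection{The classical normal form}
For a real homogeneous sum $F=\sum p_MM$ of balanced monomials of degree $j$, set $|F|_a=\sup|p_M|W(M)^{-a}$. With constants depending on the degrees, on $a\geq0$ and on $s\geq0$, we have
\begin{equation}\label{eq:class}
|\{F,F'\}|_a\lesssim|F|_a|F'|_a,\qquad\|\partial_{\bar u}F(u)\|_E\lesssim|F|_a\|u\|_E\|\langle\cdot\rangle^au\|_{\ell^1}^{j-2},
\end{equation}
for $E=\ell^1$ or $h^s$. Indeed, in a bracket the contracted index $k$ is determined by the others, and $W(\mathbf n,k)W(\mathbf n',k)\le W(\mathbf n,\mathbf n')$. The second bound is Young's inequality, because $W$ is bounded by the product of the input indices other than the largest one.

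Let $r\geq6$ be even. For $j=4,6,\dots,r$, Birkhoff's algorithm composes the Hamiltonian with the time-one flow of $\chi_j=\sum ip_M\Omega_M^{-1}M$. The sum runs over the terms $p_MM$ of degree $j$ that one chooses to remove. By Taylor's formula and \eqref{eq:class} (see \cite{BG06} or \cite[Section 2]{BG22}), this yields a symplectic map $\tau$ with
$$H\circ\tau=Z_2+Q+\mathcal R,$$
where $Q$ is a sum of balanced monomials of degree at most $r$, none of which is of the removed type. We use this in two ways.

\medskip\noindent(N1) We remove the monomials with $|\Omega|\geq\gamma$, where $\gamma\le1/2$, and we take $a=0$. With $C=C(r,s)$, the coefficients of $Q$ are bounded by $\gamma^{-C}$. For $\|u\|_{\ell^1}\le\gamma^C$,
$$\|\partial_{\bar u}\mathcal R(u)\|_{\ell^1}\le\gamma^{-C}\|u\|_{\ell^1}^{r+1},\qquad\|\tau^{\pm1}(u)-u\|_E\le\gamma^{-C}\|u\|_{\ell^1}^2\|u\|_E .$$
The maps $\tau^{\pm1}$ send smooth functions to smooth functions.

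\medskip\noindent(N2) Under the conclusion of Proposition \ref{prop:W}, we remove all the non-integrable monomials. Each step increases $a$ by $a_0$. So, for $s>a_0r+1$, $\tau$ is close to the identity near $0$ in $h^s$, $Q$ depends only on the actions, and $\|\partial_{\bar u}\mathcal R(u)\|_{h^s}\lesssim\|u\|_{h^s}^{r+1}$.

\begin{proof}[\bf Proof of Theorem \ref{thm:sharp}]
Let $r$ be the largest even integer with $s>a_0r+1$, and use (N2). As long as $\|u\|_{h^s}\le2\eps$, the norm of $\tau^{-1}(u)$ varies by $O(|t|\eps^{r+1})$. Hence $T_s(\eps)\geq\eps^{-(r-1)}$ for small $\eps$. The upper bound is Theorem \ref{thm:inst}(i) with $K=3$, which applies by Proposition \ref{prop:gamma}.
\end{proof}

\subsection{A dyadic cascade}
Let $G$ be a large integer and $R=2^G$. Consider
\begin{equation}\label{eq:dyadic}
\dot a_j=a_{j-1}^2-2a_ja_{j+1}\quad(0\le j\le G),\qquad a_{-1}=a_{G+1}=0,
\end{equation}
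with $a_0(0)=1$ and $a_j(0)=0$ for $j\geq1$. This is a shell model of Katz--Pavlovi\'c type \cite{KP05}. The next lemma is in the spirit of \cite{KZ05,BFM11}.

\begin{lemma}\label{lem:dyadic}
We have $0\le a_j\le2^{-j/2}$, and there is $T_0\le80\sqrt R$ such that
$$a_G(T_0)^2\geq\frac1{3R},\qquad\int_0^{T_0}\max_ja_j\,\mathrm dt\le30\,G .$$
\end{lemma}
\begin{proof}
Positivity follows from the variation of constants formula. The quantities $f_k=\sum_{j\le k}2^{j-k}a_j^2$ satisfy $\dot f_k=-4a_k^2a_{k+1}\le0$, and $f_G=1/R$. In particular $a_k^2\le f_k\le2^{-k}$.

Assume that at some time all the $f_j$ are at most $m^2$, where $\frac34m^2\geq1/R$. Let $k<G$. As long as $f_k>\frac34m^2$, we have $a_k^2=f_k-\frac12f_{k-1}>m^2/4$. Hence
$$\frac{\mathrm d}{\mathrm dt}\Big(a_{k+1}-\frac{2f_k}m\Big)=a_k^2-2a_{k+1}a_{k+2}+\frac8ma_k^2a_{k+1}\geq\frac{m^2}4 .$$
The differentiated quantity stays in $[-2m,m]$. So after a time $12/m$, all the $f_k$ are at most $\frac34m^2$.

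We iterate this with $m_l^2=(3/4)^l$. Let $l_*$ be the last index with $m_{l_*}^2\geq1/R$, and set $T_0=\sum_{l<l_*}12/m_l\le80\sqrt R$. The integral is at most $12l_*\le30G$. Finally $f_{G-1}(T_0)<\frac4{3R}$, so $a_G(T_0)^2=f_G-\frac12f_{G-1}(T_0)\geq\frac1{3R}$.
\end{proof}

We now embed \eqref{eq:dyadic} in a three-wave system. Set
$$\Lambda_j=\{i^k(1+i)^j:0\le k\le3\},\qquad\Lambda=\bigcup_{j=0}^G\Lambda_j,\qquad\Lambda'=\Lambda\cup(\Lambda+\Lambda).$$
The same modes appear in the short-time cascade of Carles and Faou \cite{CF12}. Note that $0\in\Lambda'$.

Let $\mathbf I$ be a set of non-zero elements of $\Z[i][\frac12]$ containing $\Lambda'\setminus\{0\}$. Let $\mathcal S$ be a symmetric set of pairs $(\nu_1,\nu_2)$ with $\nu_1\perp\nu_2$ and $\nu_1,\nu_2,\nu_1+\nu_2\in\mathbf I$. Assume that $\mathcal S$ contains all such pairs for which these three points are in $\Lambda$. For $y\in\ell^1(\mathbf I)$ define
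$$\mathcal T(y)_\nu=\sum_{\substack{(\nu_1,\nu_2)\in\mathcal S\\\nu_1+\nu_2=\nu}}y_{\nu_1}y_{\nu_2}+2\sum_{(\nu,\nu_1)\in\mathcal S}y_{\nu+\nu_1}\bar y_{\nu_1}.$$
Let $Y_\nu=ia_j/2$ for $\nu\in\Lambda_j$, and $Y_\nu=0$ outside $\Lambda$. Then $\|Y\|_{\ell^1}<7$.

By Pythagoras' theorem, the only triads inside $\Lambda$ are $(\nu,\pm i\nu,(1\pm i)\nu)$. So \eqref{eq:dyadic} says that $i\dot Y=\mathcal T(Y)$ on $\Lambda$. The remaining part $e:=\mathcal T(Y)-i\dot Y$ is supported in $\Lambda'\setminus\Lambda$.

\begin{lemma}\label{lem:stab}
There is an absolute constant $A_0$ such that the following holds for $G$ large. Let $D$ be a real bounded multiplier with $D=0$ on $\Lambda$ and $|D|\geq R^{A_0}$ on $\Lambda'\setminus(\Lambda\cup\{0\})$. If, on $[0,T']\subset[0,T_0]$,
$$i\dot y=Dy+\mathcal T(y)+f,\qquad y(0)=Y(0),\qquad\|f\|_{\ell^1}\le R^{-A_0},$$
then $\|y-Y\|_{\ell^1}\le1/R$ on $[0,T']$.
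\end{lemma}
\begin{proof}
We first bound the propagator of $i\dot w=Dw+\mathrm d\mathcal T(Y)w$ between any two times of $[0,T_0]$.

\step{Bound in $\ell^2$.} The $\mathbb C$-linear part of $\mathrm d\mathcal T(Y)$ is Hermitian. The other part is
$$w\mapsto2\sum_{(\nu,\nu_1)\in\mathcal S}Y_{\nu+\nu_1}\bar w_{\nu_1}.$$
If $\nu\perp\nu_1$ and $\nu+\nu_1\in\Lambda$, then $|\nu-\nu_1|^2=|\nu+\nu_1|^2$ is a power of $2$. By unique factorization in $\Z[i]$, $(\nu-\nu_1)/(\nu+\nu_1)$ is a power of $i$. It is not $\pm1$, so $\nu_1=\pm i\nu$. This operator has therefore at most two entries in each row and each column, and its norm is at most $2\max_ja_j$. By Lemma \ref{lem:dyadic}, the propagator is bounded by $e^{60G}$ on $\ell^2$.

\step{Bound in $\ell^1$.} Take a datum of modulus one supported at a single point $\nu$, and expand the solution in powers of $\mathrm d\mathcal T(Y)$. The $k$-th term has $\ell^1$ norm at most $(CT_0)^k/k!$. It is supported in $\pm\nu+\{\lambda\in\Z^2:|\lambda|\le k\sqrt R\}$. Hence the solution has $\ell^1$ norm at most $1$ outside a set of $O(T_0^2R)$ points. On this set we use the $\ell^2$ bound and the Cauchy--Schwarz inequality. So the propagator is bounded on $\ell^1$ by $R^{C_1}$, with $C_1\geq1$ absolute.

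\step{Conclusion.} Set $A_0=2C_1+2$ and $w=y-Y+D^{-1}e$. Since $e$ and $\dot e$ are bounded in $\ell^1$, we have $\|w(0)\|_{\ell^1}\lesssim R^{-A_0}$ and
$$i\dot w=Dw+\mathrm d\mathcal T(Y)w+O_{\ell^1}\big(R^{-A_0}+\|w\|_{\ell^1}^2\big).$$
As $T_0\le80\sqrt R$, Duhamel's formula and a continuity argument give $\|w\|_{\ell^1}\le R^{-C_1-1}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:inst}}
Fix an even integer $r\geq5(1+4s/\sigma)$ and take $G$ large. Set
$$\mu=\eps R^{-A_1},$$
where $A_1$ is a large constant chosen last. We write $x\preceq y$ if $x\le R^Cy$, with $C$ depending on $s,\sigma,V$ but not on $G$, $\eps$ or $A_1$.

\step{The directions.} Let $m=(1,5R)$, let $q=R^{A_0+3}$ (we take $A_0$ to be an integer), and let $\eta=|m|/q$. For $\nu\in\Lambda'$ set $e_\nu=q\nu+m$. These vectors are pairwise non-collinear. Indeed, for $\nu\ne\nu'$,
$$\det(e_\nu,e_{\nu'})=q\big(q\det(\nu,\nu')+\det(\nu-\nu',m)\big),$$
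and $0<|\det(\nu-\nu',m)|<q$ because $m$ is primitive and longer than $\nu-\nu'$.

\step{The low modes.} To each $e=e_\nu$ we attach two pairs of points,
$$\{a_\nu^-,b_\nu^-\}=\{te+le^\perp,\ te-le^\perp\},\qquad\{a_\nu^+,b_\nu^+\}=\{t'e+3l'e^\perp,\ t'e+l'e^\perp\},$$
where $e^\perp=ie$ and $t,l,t',l'$ are positive integers. We require that no difference of points from two different pairs be orthogonal to any $e_{\nu'}$. If the pairs are chosen one after the other, this excludes $O((\#\Lambda')^2)$ lines in the plane of the two parameters. So we can take all the parameters $\preceq1$.

Let $S$ be the union of the pairs. For each pair $\{a,b\}$ set
$$\kappa=\frac{8|a-b|^2}{(\omega_a-\omega_b)^2-|a-b|^4}.$$
We have $\big||a|^2-|b|^2\big|=0$ for the first kind of pair and $2|a-b|^2$ for the second. Since $V$ is bounded and $|a-b|\geq R$, we get $\kappa_\nu^-<0<\kappa_\nu^+$ and $|\kappa_\nu^\pm|^{\pm1}\preceq1$.

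\step{The high modes.} Let $N$ be the smallest power of $2$ such that $N\geq\mu^{-4/\sigma}$ and $|V_n|\le\mu^4/8$ for $|n|\geq N$. Then $N\lesssim\mu^{-4/\sigma}$. Set
$$n_\nu=Ne_\nu,\qquad\theta=\tfrac18\,\eps\,(3Nq)^{-s},\qquad\beta=\theta/\eta .$$
The pump is the mode $n_0=Nm$. It will have amplitude $\beta$, and the cascade will have amplitude $\theta$. By the choices of $\sigma$ and $r$,
\begin{equation}\label{eq:sizes}
\theta\le\beta\le N^{-s}\le\mu^4,\qquad\beta\preceq\theta,\qquad\mu^r\preceq\theta^5 .
\end{equation}
For $A_1$ large, the points $n_\nu$ are far from $S$.

\step{The normal form.} We apply (N1) with
$$\gamma=\min\big(\{1/2\}\cup\{\gamma_r(n):n\in S\ \text{or}\ |V_n|>1/8\}\big).$$
By strong non-resonance, $1/\gamma\preceq1$. Every monomial of $Q$ has zero charge at each point of $S$. So $Q$ is a function of $\xi=(|u_a|^2)_{a\in S}$ and of $z=(u_n)_{n\notin S}$. Since its monomials are balanced,
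\begin{equation}\label{eq:Q}
Q=Q_0(\xi)+\sum_{n\notin S}\lambda_n(\xi)|z_n|^2+Q_4(z)+Q'(\xi,z).
\end{equation}
Here $Q_4$ is the part of $P(z)$ with $|\Omega|<\gamma$. The monomials of $Q'$ have degree at least $4$ in $z$, and at least $6$ in $u$.

In a non-integrable monomial of $Q_4$, every index has a non-zero charge, so all the indices satisfy $|V_n|\le1/8$. Therefore $|n_1|^2-|n_2|^2+|n_3|^2-|n_4|^2=0$, which means that the indices form a rectangle. Conversely, $Q_4$ contains all the integrable terms of $P(z)$. It also contains all the rectangles with vertices among the $n_\nu$, since for them $|\Omega|\le\mu^4/2<\gamma$.

\step{The frequency shifts.} We compute $\lambda_n$ to second order, for $n=n_\nu$. The first order term is $2|\xi|_1$. Write $P=P^{\mathrm{res}}+P^{\mathrm{nr}}$, where $P^{\mathrm{nr}}=\sum p_MM$ is the removed part. The sextic terms after the first step are $\{P^{\mathrm{res}},\chi_4\}+\frac12\{P^{\mathrm{nr}},\chi_4\}$, and the next steps do not change their integrable part.

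The bracket of a balanced quartic monomial with a non-integrable one is integrable only if they are conjugate, or if it vanishes. So this integrable part is
$$-\frac12\sum_M\frac{p_M^2}{\Omega_M}\sum_jl_j|l_j|\,\frac{|M|^2}{|u_j|^2},$$
where $M$ runs over the monomials of $P^{\mathrm{nr}}$ and $l_j$ is the charge of $M$ at $j$.

Let $a,b\in S$. Up to conjugation, two kinds of monomials contribute to $\xi_a\xi_b|z_n|^2$.
\begin{itemize}
\item The monomial $u_nu_{a+b-n}\bar u_a\bar u_b$ has divisor at least $N^2$.
\item If $k=a-b\ne0$, the monomial $u_nu_a\bar u_b\bar u_{n+k}$ has $p_M=2$ and contributes
$$\frac4{\omega_a-\omega_b-|k|^2-2n\cdot k+V_n-V_{n+k}}.$$
There is a similar term with $a$ and $b$ exchanged.
\end{itemize}
If $k\cdot e_\nu\ne0$, these last contributions are $O(1/N)$. Otherwise $\{a,b\}$ is one of the two pairs attached to $\nu$, and the two contributions add up to $\kappa_\nu^\pm+O(\mu^4)$. Hence, for $|\xi|_1\preceq\mu^2$,
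\begin{equation}\label{eq:shift}
\Big|\lambda_{n_\nu}(\xi)-2|\xi|_1-\sum_\pm\kappa_\nu^\pm\,\xi_{a_\nu^\pm}\xi_{b_\nu^\pm}\Big|\preceq\mu^4(N^{-1}+\mu^2).
\end{equation}

\step{Tuning.} As in KAM theory \cite{KuP96}, we use the actions as parameters. For $x\in[\frac12,\frac32]^{\Lambda'}$ set
$$\xi_{a_\nu^-}=\xi_{b_\nu^-}=\mu^2|\kappa_\nu^-|^{-1/2},\qquad\xi_{a_\nu^+}=\xi_{b_\nu^+}=\mu^2(x_\nu/\kappa_\nu^+)^{1/2},$$
and define $d_n=V_n+\lambda_n(\xi)-2|\xi|_1$. By \eqref{eq:shift}, for $A_1$ large,
$$d_{n_\nu}=\mu^4\big(x_\nu-1+h_\nu(x)\big),\qquad\text{with $h_\nu$ continuous and }|h_\nu|\le1/4.$$
By Brouwer's theorem, the $d_{n_\nu}$ can be given any prescribed values in $[-\mu^4/8,\mu^4/8]$. We fix $x$, and hence $\xi$, so that
\begin{equation}\label{eq:tune}
d_{n_0}=-\beta^2,\qquad d_{n_\nu}=-2\beta^2\ \text{ for }\nu\in\Lambda,\qquad d_{n_\nu}=\mu^4/8\ \text{ for the other }\nu\in\Lambda'.
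\end{equation}

\step{The solution.} Let $u$ be the solution with $u(0)=\tau(v(0))$, where
$$v_a(0)=\sqrt{\xi_a}\ \ (a\in S),\qquad v_{n_0}(0)=\beta,\qquad v_{n_\nu}(0)=\theta Y_\nu(0)\ \ (\nu\in\Lambda_0),$$
and the other coordinates vanish. It is smooth. Set $v=\tau^{-1}(u)$ and $T=T_0/(\beta\theta)\preceq\theta^{-2}$. For $n\notin S$, let $z_n=e^{it(|n|^2+2|\xi|_1)}v_n$. This rotation preserves $Q_4$, which is supported on rectangles. By \eqref{eq:Q},
\begin{equation}\label{eq:z}
i\dot z_n=d_nz_n+\partial_{\bar z_n}Q_4(z)+E_n .
\end{equation}
The error $E$ comes from $Q'$, from $\mathcal R$ and from the variation of the $|v_a|^2$.

Let $\mathbf I$ be the set of the points $(n-n_0)/(Nq)$ with $n\notin S\cup\{n_0\}$. It is contained in $\Z[i][\frac12]$ because $Nq$ is a power of $2$. Write
$$z_{n_0}=\beta b,\qquad z_{n_0+Nq\nu}=\theta y_\nu\quad(\nu\in\mathbf I).$$
We argue by bootstrap, on a subinterval of $[0,T]$ starting at $0$ on which
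\begin{equation}\label{eq:boot}
|v_a|\le2\sqrt{\xi_a}\ \ (a\in S),\qquad|b|\le2,\qquad\|y\|_{\ell^1}\le8 .
\end{equation}
There $\|v\|_{\ell^1}\preceq\mu$ and $\|z\|_{\ell^1}\le3\beta$. By \eqref{eq:sizes}, $\|\partial_{\bar u}\mathcal R(v)\|_{\ell^1}\preceq\mu\theta^5$. Only $\mathcal R$ changes $|v_a|$, so $\big||v_a|-\sqrt{\xi_a}\big|\preceq\mu\theta^3$. This improves the first bound in \eqref{eq:boot}. It also gives
$$\|E\|_{\ell^1}\preceq\mu^2\theta^3\beta+\mu^2\beta^3+\mu\theta^5\preceq\mu\theta^3 .$$
So $\|E\|_{\ell^1}\le\theta^3$ for $A_1$ large.

We now use the time variable $\beta\theta t\in[0,T_0]$, and we sort the terms of $Q_4$ by the number of factors at $n_0$. Apart from $\frac12|z_{n_0}|^4$, a rectangle with at least two such factors is a term $2|z_{n_0}|^2|z_n|^2$. The rectangles with exactly one such factor define a set $\mathcal S$ of triads as in Lemma \ref{lem:stab}. By \eqref{eq:tune} and \eqref{eq:z}, with absolute constants,
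\begin{align*}
i\dot b&=\eta^{-1}(|b|^2-1)b+2\eta\|y\|_{\ell^2}^2b+O(\eta^2),\\
i\dot y&=Dy+\mathcal T(y)+2\eta^{-1}(|b|^2-1)y+O_{\ell^1}(|b-1|+\eta),
\end{align*}
where $D_\nu=(d_{n_0+Nq\nu}+2\beta^2)/(\beta\theta)$.

The first equation gives $\big||b|^2-1\big|\lesssim\eta^2T_0$, and then $|b-1|\lesssim\eta T_0^2\lesssim\eta R$. So the last two terms of the second equation are $O(\eta R)=O(R^{-A_0-1})$. Moreover $D=0$ on $\Lambda$, and $D\geq\mu^{-4}/8\geq R^{A_0}$ on $\Lambda'\setminus(\Lambda\cup\{0\})$. Lemma \ref{lem:stab} gives $\|y-Y\|_{\ell^1}\le1/R$. All the bounds in \eqref{eq:boot} are thus improved, and they hold up to time $T$.

\step{Conclusion.} Since $s\geq1$, the pump satisfies $\beta\langle n_0\rangle^s\le\theta\eta^{s-1}(2Nq)^s\le\eps/8$. The four modes of $\Lambda_0$ contribute at most $\eps/8$ to $\|v(0)\|_{h^s}$, and the contribution of $S$ is $\preceq\mu$. So $\|v(0)\|_{h^s}\le\eps/2$ and, by (N1), $\|u(0)\|_{H^s}\le\eps$.

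Let $\nu\in\Lambda_G$. We have $v_{n_\nu}(0)=0$ and $|n_\nu|\geq Nq\sqrt R/2$. By Lemma \ref{lem:dyadic}, $|v_{n_\nu}(T)|\geq\theta/(4\sqrt R)$. Hence
\begin{equation}\label{eq:final}
\langle n_\nu\rangle^s|v_{n_\nu}(T)|\geq\frac{6^{-s}}{32}R^{\frac{s-1}2}\eps .
\end{equation}
Finally, $A_1$ being now fixed, $T\preceq\eps^{-2}N^{2s}$ gives $T\le R^C\eps^{-2-8s/\sigma}$.

If $s>1$, we use $\|u(T)\|_{H^s}\geq\frac12\|v(T)\|_{h^s}$. We take the smallest admissible $G$ for which the right-hand side of \eqref{eq:final} exceeds $2K\eps$. Then $R\le K^C$, and (i) follows.

If $s=1$, we fix $G$. Conservation of mass and energy gives $\|u(t)\|_{H^1}\lesssim\eps$. By (N1), $\|u-v\|_{h^1}\preceq\mu^2\eps$ at the times $0$ and $T$. So \eqref{eq:final} gives (ii), with $n=n_\nu$.\qed

\end{document}
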